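\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Min}{Min}

\title[Harbourne's Conjecture for monomial curves and primes]{Harbourne's Conjecture for space monomial curves and for prime ideals}
\author{Claude}
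\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the defining ideal $P$ of a space monomial curve $(t^a,t^b,t^c)$ satisfies $P^{(2n-1)} \subseteq P^n$ for every $n$ and over every field, and that $2n-1$ is the best possible exponent. We also settle Harbourne's Conjecture for arbitrary primes: for $h,n \geqslant 2$, the containment $P^{(hn-h+1)} \subseteq P^n$ holds for all primes of height $h$ in $k\llbracket x_0,\ldots,x_h\rrbracket$ if and only if $n$ is a power of the characteristic of $k$. In particular, some prime of height $2$ in $\mathbb{C}\llbracket x,y,z\rrbracket$ has $P^{(3)} \nsubseteq P^2$, which answers a question of Huneke.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a radical ideal in a regular ring $R$. Its {\bf symbolic powers} are the ideals
$$I^{(n)} = \bigcap_{P \in \Min(I)} \left( I^n R_P \cap R \right),$$
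and the containment problem asks how large $m$ must be for $I^{(m)}$ to lie in $I^n$. The basic result involves the {\bf big height} of $I$, the maximum of the heights of its minimal primes.

\begin{theorem}[\cite{ELS,HH,MS,Mur}]\label{ELS}
If $I$ has big height $h$, then $I^{(hn)} \subseteq I^n$ for all $n \geqslant 1$.
\end{theorem}

Two well-known problems concern lowering the exponent $hn$.

\begin{question}[Huneke]\label{huneke}
Does every height $2$ prime $P$ of a regular local ring satisfy $P^{(3)} \subseteq P^2$?
\end{question}

\begin{conjecture}[Harbourne \cite{Primer}]\label{harbourne}
If $I$ has big height $h$, then $I^{(hn-h+1)} \subseteq I^n$ for all $n \geqslant 1$.
\end{conjecture}

In characteristic $p$, Harbourne's containment holds when $n$ is a power of $p$, by the pigeonhole argument of Hochster and Huneke \cite{HH}, and for all $n$ when $R/I$ is F-pure \cite{GH}. It fails for some sets of points: over $\mathbb{C}$ with $h=n=2$ \cite{DST}, and in odd characteristic for certain other $h$ and $n$ \cite{HS}. To our knowledge, no failure has been recorded for a prime ideal (see \cite[Question 4.7]{GS}), nor in characteristic $0$ with $(h,n) \neq (2,2)$ (see \cite[Section 3.3]{Har}). Grifo \cite{Gri} conjectured that for each $I$ the containment holds when $n \gg 0$, and Bisui, H\`a and Mahato \cite{BHM} have recently proved this. Their theorem does not decide the containment for any given $n$.

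The main test case for Question \ref{huneke} has been the prime $P(a,b,c)$ defining the space monomial curve $(t^a,t^b,t^c)$. For these primes, Grifo \cite{Gri} proved Harbourne's containment for $n=2$ when $\ch k \neq 3$ and for $n=3$ when $\ch k \neq 2$. Nishida \cite{Nis} had independently obtained the case $n=2$ over any field. The case $n \gg 0$ is due to Grifo, Huneke and Mukundan \cite{GHM} and Fukumuro and Irie \cite{FI}, and \cite{GS} treats curves whose symbolic Rees algebra is generated in degree at most $6$. We prove the whole conjecture for this class.

\begin{theoremx}[see Theorem \ref{thm curves} and Proposition \ref{sharp}]\label{A}
Let $k$ be any field, and let $P = P(a,b,c)$ in $k[x,y,z]$ or $k\llbracket x,y,z\rrbracket$. Then
$$P^{(2n-1)} \subseteq P^n \quad \text{for all } n \geqslant 1.$$
For each $n \geqslant 2$, there are $a,b,c$ for which $P^{(2n-2)} \nsubseteq P^n$.
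\end{theoremx}

The proof uses a dual form of Seceleanu's homological criterion \cite{Sec}, set up in Section \ref{section criterion}. The examples for sharpness are implicit in \cite{FI}. The containment extends to all positively graded toric primes of height $2$ (Corollary \ref{toric}), but not to all monomial curves in $4$-space (Example \ref{four space}).

One would like to remove the hypothesis that the curve is monomial. This is impossible: for primes in general, the Frobenius case is the only one in which Harbourne's containment holds.

\begin{theoremx}[see Theorem \ref{thm primes}]\label{B}
Let $k$ be a field and $h,n \geqslant 2$. The containment
$$P^{(hn-h+1)} \subseteq P^n$$
holds for all primes $P$ of height $h$ in $k\llbracket x_0,\ldots,x_h\rrbracket$ if and only if $\ch k = p>0$ and $n$ is a power of $p$.
\end{theoremx}

Thus Question \ref{huneke} has a negative answer in $k\llbracket x,y,z\rrbracket$ unless $\ch k = 2$; Example \ref{explicit} gives an explicit prime. Theorems \ref{ELS}, \ref{A} and \ref{B} determine the least $m$ such that $P^{(m)} \subseteq P^n$ for all height $2$ primes of $k\llbracket x,y,z\rrbracket$: for $n \geqslant 2$, it is $2n-1$ if $n$ is a power of $\ch k$, and $2n$ otherwise. They also show that the threshold in \cite{BHM} cannot be chosen uniformly, even for irreducible curve germs in $\mathbb{C}^3$.

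The same construction gives counterexamples among finite subsets of $\mathbb{P}^h_{\mathbb{C}}$ for all $h,n \geqslant 2$ (Corollary \ref{points}). It also shows that the exponent $hn$ is optimal for primes of any height when the characteristic is large (Theorem \ref{large p}). We do not know whether $hn$ is optimal when $h \geqslant 3$ in characteristic $0$.

\section{Harbourne's Conjecture for prime ideals}\label{section primes}

Fix a field $k$ and $h \geqslant 2$, and let $A = k[y_1,\ldots,y_{h-1},z]$ with the standard grading. Given a form $q \in A$ of degree $e \geqslant 2$ that is monic in $z$, consider the complete intersection
$$\q = (q_1,\ldots,q_h) = (y_1^e,\ldots,y_{h-1}^e,q).$$
We will look for positive integers $a,m,n$ such that
\begin{equation}\label{key}
z^{a-1} \notin \q \qquad \text{and} \qquad z^{na-1} \in \q^m.
\end{equation}
This is a statement about ordinary powers only. We first show that it yields a prime with $P^{(m)} \nsubseteq P^n$, by deforming $\q$ to a curve and then blowing down.

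Let
$$R = k[x,xy_1,\ldots,xy_{h-1},z] \subseteq A[x].$$
This is a polynomial ring in $h+1$ variables, and $R[1/x] = A[x,1/x]$. Write $\widehat{R}$ for its completion at the ideal generated by those variables. The map $\pi \colon A[x] \to A$ that sets $x=0$ sends $R$ onto $k[z]$, and induces $\widehat{R} \to k\llbracket z\rrbracket$. Given $s \geqslant 1$ and $\epsilon_1,\ldots,\epsilon_h \in A$ of degree at most $1$, put
$$J = (q_1 - x^s\epsilon_1, \ldots, q_h - x^s\epsilon_h) \subseteq A[x] \qquad \text{and} \qquad I = J \cap R.$$
In the grading with $\deg x = 0$, the top degree forms of the generators of $J$ are the regular sequence $q_1,\ldots,q_h$. Hence $A[x]/J$ is a free $k[x]$-module of rank $e^h$.

\begin{lemma}\label{lift}
Suppose that \eqref{key} holds and $s \geqslant na$. Then $\pi(I) \subseteq (z^a)$, and there is $g \in R$ with $g \in I^m R[1/x]$ and $\pi(g) = z^{na-1}$.
\end{lemma}

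\begin{proof}
Since $\pi(J) = \q$ is homogeneous and $z^{a-1} \notin \q$, we have $\pi(I) \subseteq \q \cap k[z] \subseteq (z^a)$.

Write $z^{na-1} = \Phi(q_1,\ldots,q_h)$, where $\Phi$ is a form of degree $m$ whose coefficients are forms of degree $na-1-me$ in $A$. Then
$$g := \Phi(q_1 - x^s\epsilon_1,\ldots,q_h - x^s\epsilon_h) = z^{na-1} + x^s g_1,$$
where $g_1 \in A[x]$ has degree less than $s$ in $y_1,\ldots,y_{h-1},z$. Therefore $g \in R$. Finally, $g \in J^m$ and $J R[1/x] = I R[1/x]$.
\end{proof}

\begin{proposition}\label{make prime}
Let $s$ be prime to $e$, and take $(\epsilon_1,\ldots,\epsilon_h) = (z,y_1,\ldots,y_{h-2},1)$. Then $P = I\widehat{R}$ is a prime of height $h$. If \eqref{key} holds and $s \geqslant na$, then $P^{(m)}$ is not contained in $P^n$, nor in its integral closure.
\end{proposition}

\begin{proof}
Let $L$ be a residue field of the $k((x))$-algebra $B = (A[x]/J) \otimes_{k[x]} k((x))$, which has dimension $e^h$ as a vector space. Let $\nu$ be the valuation on $L$ extending the $x$-adic one. Writing $y_0 = z$, the equations of $J$ give
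$$\nu(q) = s \qquad \text{and} \qquad \nu(y_l) = \frac{s+\nu(y_{l-1})}{e} \quad \text{for } 1 \leqslant l \leqslant h-1.$$
If $\nu(z) \geqslant s/(e-1)$, then every $\nu(y_l) \geqslant s/(e-1)$, so $\nu(q) > s$, a contradiction. Thus $\nu(z) < s/(e-1)$, which forces $\nu(z) < \nu(y_1) < \cdots < \nu(y_{h-1})$. As $q$ is monic in $z$, we get $s = \nu(q) = e\,\nu(z)$, and so
$$\nu(y_{h-1}) = s\,(1+e+\cdots+e^{h-1})/e^h.$$
This fraction is in lowest terms. Hence $[L:k((x))] \geqslant e^h$, and $B=L$ is a field.

The ring $R/I$ is a $k[x]$-subalgebra of the finite free algebra $A[x]/J$. Therefore $(R/I) \otimes_{k[x]} k\llbracket x\rrbracket$ is a subring of $B$ that is finite over $k\llbracket x\rrbracket$, so it is a complete local domain of dimension $1$. Since $\pi(I) \subseteq \q \cap k[z] \subseteq (z)$, the origin lies on $V(I)$, and this local domain is $\widehat{R}/P$. Thus $P$ is a prime of height $h$, and $x \notin P$.

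The element $g$ of Lemma \ref{lift} now lies in $P^{(m)}$. Its image $z^{na-1}$ in $k\llbracket z\rrbracket$ is outside the integrally closed ideal $(z^{na})$, which contains the image of $P^n$.
\end{proof}

It remains to find $q$. We use multi-index notation in variables $t = (t_1,\ldots,t_{h-1})$: we write $|\kappa|$ for the sum of the entries of $\kappa$, $\one = (1,\ldots,1)$, and $[t^\kappa]f$ for the coefficient of $t^\kappa$ in a power series $f$. Let $v = q(t_1,\ldots,t_{h-1},1)$, so that $v(0)=1$. For a vector $\bi$ of positive integers and $j \geqslant 1$, put
$$\q_{\bi,j} = \left( y_1^{e i_1},\ldots,y_{h-1}^{e i_{h-1}}, q^j \right).$$

\begin{lemma}\label{membership}
\begin{enumerate}[(a)]
\item $\q^m$ is the intersection of the ideals $\q_{\bi,j}$ with $|\bi|+j = m+h-1$.
\item Let $N \geqslant je$. Then $z^N \in \q_{\bi,j}$ if and only if $[t^\kappa]v^{-j} = 0$ for every $\kappa$ with $|\kappa| > N-je$ and $\kappa_l < e i_l$ for all $l$.
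\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is an identity of monomial ideals in $k[q_1,\ldots,q_h]$, and $A$ is free over this ring. For (b), set $z=1$. By homogeneity, $z^N \in \q_{\bi,j}$ if and only if there is a polynomial $c(t)$ of degree at most $N-je$ with $cv^j \equiv 1$, that is, $c \equiv v^{-j}$, modulo $(t_1^{ei_1},\ldots,t_{h-1}^{ei_{h-1}})$.
\end{proof}

When $m = hn-h+1$, only coefficients near the corner $e\bi$ will matter. The next lemma lets us control these independently of each other.

\begin{lemma}\label{coefficients}
Let $\Theta \subseteq \mathbb{Q}_{>0}^{h-1}$ be a finite set containing $\one$. Let $\mathcal{J}$ be a finite set of positive integers that are nonzero in $k$, with $1 \in \mathcal{J}$. There exist $E \geqslant 1$ with $E\Theta \subseteq \mathbb{Z}^{h-1}$, and $u \in k[t]$ with $u(0)=1$ and $\deg u \leqslant E$, such that for $(\theta,j) \in \Theta \times \mathcal{J}$,
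$$[t^{E\theta}]\,u^{-j} \neq 0 \quad \text{if and only if} \quad (\theta,j) = (\one,1).$$
\end{lemma}

\begin{proof}
For $\ell \geqslant 1$, let $w_\ell = \left( \binom{\ell+j-1}{\ell} \right)_{j \in \mathcal{J}} \in k^{\mathcal{J}}$. We claim that the vectors $w_\ell$, for primes $\ell$ beyond any given bound, span $k^{\mathcal{J}}$. Suppose that $\sum_j \lambda_j \binom{\ell+j-1}{\ell} = 0$ for all large primes $\ell$. In characteristic $0$, the binomial coefficients are polynomials in $\ell$ of distinct degrees, so all $\lambda_j$ vanish. In characteristic $p$, they are periodic in $\ell$ with period a power of $p$, so by Dirichlet's theorem the relation holds for all $\ell$ prime to $p$. Then the series $\sum_j \lambda_j (1-\xi)^{-j}$ has derivative $0$, so $j\lambda_j = 0$ for all $j$. This proves the claim.

Choose $D \geqslant 1$ with $D\Theta \subseteq \mathbb{Z}^{h-1}$. By the claim, there are pairwise disjoint sets of primes $\mathcal{L}_\theta$, for $\theta \in \Theta$, such that each $\{w_\ell \mid \ell \in \mathcal{L}_\theta\}$ is a basis of $k^{\mathcal{J}}$ and all these primes exceed $D\max_{\theta \in \Theta} |\theta|$. For $\ell \in \mathcal{L}_\theta$, write $\theta_\ell = \theta$, and let $n_\ell$ be the first entry of $D\theta_\ell$, so that $0 < n_\ell < \ell$. With $\ell$ ranging over all the chosen primes, set
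$$E = D\prod_\ell \ell \qquad \text{and} \qquad u = 1 - \sum_\ell c_\ell\, t^{E\theta_\ell/\ell},$$
with coefficients $c_\ell$ to be determined. Note that $\deg u \leqslant E$.

A product $\prod c_\ell^{\mu_\ell}$ contributes to $[t^{E\theta}]u^{-j}$ only if $\sum \mu_\ell\theta_\ell/\ell = \theta$. In that case $\sum \mu_\ell n_\ell/\ell$ is an integer, so $\ell \mid \mu_\ell$ for every $\ell$. Writing $\gamma_\ell = c_\ell^{\ell}$, we obtain
\begin{equation}\label{triangular}
[t^{E\theta}]\,u^{-j} = \sum_{\ell \in \mathcal{L}_\theta} \binom{\ell+j-1}{\ell}\gamma_\ell + \big(\text{a polynomial in the } \gamma_\ell \text{ with } |\theta_\ell| < |\theta| \big).
\end{equation}
This system is block triangular with invertible diagonal blocks. By induction on $|\theta|$, we can choose $\gamma_\ell \in k$ so that the right-hand sides take any prescribed values, and in particular vanish exactly when required.

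Finally, we arrange that each $\gamma_\ell$ is an $\ell$-th power in $k$. The right-hand sides of \eqref{triangular} are homogeneous if $\gamma_\ell$ has degree $n_\ell$, so we may replace every $\gamma_\ell$ by $\lambda^{n_\ell}\gamma_\ell$, for any $\lambda \in k^\times$. Choose integers $r_\ell$, divisible by all the other chosen primes, with $r_\ell n_\ell \equiv -1 \pmod{\ell}$. Then $\lambda = \prod_{\gamma_\ell \neq 0} \gamma_\ell^{r_\ell}$ makes each $\lambda^{n_\ell}\gamma_\ell$ an $\ell$-th power.
\end{proof}

\begin{proposition}\label{find q}
Given $n_0 \geqslant 2$, there are $q$ and $a$ such that \eqref{key} holds with $m = hn-h+1$ for every $2 \leqslant n \leqslant n_0$ that is not a power of $\ch k$.
\end{proposition}

\begin{proof}
Let $r = hn_0$. Let $p = \ch k$ if this is positive, and $p=1$ otherwise. For each $(\bi,j)$ with positive entries and $|\bi|+j \leqslant r$, write $j = p^f j'$ with $j'$ nonzero in $k$. Apply Lemma \ref{coefficients} to finite sets $\Theta$ and $\mathcal{J}$ containing all the resulting $\bi/p^f$ and $j'$. Since
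$$[t^{E\bi}]\,u^{-j} = \left( [t^{E\bi/p^f}]\,u^{-j'} \right)^{p^f},$$
for these pairs we have
\begin{equation}\label{pattern}
[t^{E\bi}]\,u^{-j} \neq 0 \quad \text{if and only if} \quad (\bi,j) = (p^f\one,p^f) \text{ for some } f \geqslant 0.
\end{equation}
Now put
$$e = rE+1, \qquad v = u(t_1^r,\ldots,t_{h-1}^r), \qquad q = z^e\, v(y_1/z,\ldots,y_{h-1}/z), \qquad a = h(e-1)+1.$$
The exponent $\kappa = (e-1)\one = rE\one$ has $|\kappa| = a-e$ and $[t^\kappa]v^{-1} \neq 0$. By Lemma \ref{membership}, $z^{a-1} \notin \q_{\one,1} = \q$.

Let $n$ be as in the statement, and $N = na-1 = hne-(h-1)n-1$. We must show that $z^N \in \q_{\bi,j}$ whenever $|\bi|+j = hn$. Here
$$N-je = |\bi|e-(h-1)n-1 \geqslant 0,$$
because $e>n$. The exponents to be tested in Lemma \ref{membership} are therefore $\kappa = e\bi-\delta$, where $\delta$ has positive entries and $|\delta| \leqslant (h-1)n$. Suppose that $[t^\kappa]v^{-j} \neq 0$. Then $r$ divides each $\kappa_l = rEi_l + (i_l-\delta_l)$. As $|i_l-\delta_l| < r$, we get $\delta = \bi$ and $\kappa = rE\bi$. By \eqref{pattern}, $hn = |\bi|+j = hp^f$, contrary to the choice of $n$.
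\end{proof}

\begin{theorem}\label{thm primes}
Let $k$ be a field and $h,n_0 \geqslant 2$. There is a prime $P$ of height $h$ in $k\llbracket x_0,\ldots,x_h\rrbracket$ such that, for $2 \leqslant n \leqslant n_0$,
$$P^{(hn-h+1)} \subseteq P^n \quad \text{if and only if} \quad n \text{ is a power of } \ch k.$$
When $n$ is a power of $\ch k$, the containment holds for every prime of height $h$.
\end{theorem}

\begin{proof}
The last assertion is the Hochster--Huneke containment $P^{(hn-h+1)} \subseteq P^{[n]}$; see \cite{HH} and \cite[Section 1]{Gri}. For the rest, take $q$ and $a$ from Proposition \ref{find q}, and apply Proposition \ref{make prime} with any $s \geqslant n_0a$ prime to $e$.
\end{proof}

\begin{example}\label{explicit}
Let $k = \mathbb{C}$ and $h=2$. Choose $\beta$ with $4\beta^3 = 7$, and let
$$q = z^{19} - y^9z^{10} - \beta y^{12}z^7 + 2y^{18}z, \qquad v = 1-t^9-\beta t^{12}+2t^{18}.$$
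Then $v$ is a polynomial in $t^3$, and
$$[t^{18}]v^{-1} = -1, \qquad [t^{18}]v^{-3} = -6+6 = 0, \qquad [t^{36}]v^{-2} = 12-24+4\beta^3+5 = 0.$$
By Lemma \ref{membership}, $z^{36} \notin \q$ and $z^{73} \in \q^3$. Hence
$$\left( y^{19}-x^{74}z,\ q-x^{74} \right) \cap \mathbb{C}[x,xy,z]$$
generates a prime $P$ of height $2$ in $\mathbb{C}\llbracket x,xy,z\rrbracket$ with $P^{(3)} \nsubseteq P^2$.
\end{example}

A different deformation of $\q$ gives counterexamples in the original setting of Conjecture \ref{harbourne}.

\begin{corollary}\label{points}
For all $h,n \geqslant 2$, there is a finite set of points in $\mathbb{P}^h_{\mathbb{C}}$ whose radical ideal $\mathcal{I}$ satisfies $\mathcal{I}^{(hn-h+1)} \nsubseteq \mathcal{I}^n$.
\end{corollary}

\begin{proof}
Take $q$ and $a$ from Proposition \ref{find q}, $s \geqslant na$, and $(\epsilon_1,\ldots,\epsilon_h) = (1,\ldots,1,\lambda)$ with $\lambda \in \mathbb{C}$ general. The fiber of $V(J)$ over $x=1$ consists of $e^h$ distinct points with nonzero coordinates. Since $A[x]/J$ is free over $\mathbb{C}[x]$, it follows that $I$ is the radical ideal of a union of curves, none contained in a coordinate hyperplane. Moreover, $J$ and $I$ are homogeneous for $\deg x = e$ and $\deg y_l = \deg z = s$.

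Let $\mathcal{I}$ be the extension of $I$ along the graded map $R \to \mathbb{C}[X,Y_1,\ldots,Y_{h-1},Z]$ given by
$$x \mapsto X^e, \qquad xy_l \mapsto Y_l^{e+s}, \qquad z \mapsto Z^s.$$
This map is finite and flat, and it is \'etale off the coordinate hyperplanes. So $\mathcal{I}$ is the radical ideal of a finite subset of $\mathbb{P}^h$ that misses $X=0$. The element $g$ of Lemma \ref{lift} thus lies in $\mathcal{I}^{(hn-h+1)}$. Setting $X$ and all the $Y_l$ equal to $0$ shows that $g \notin \mathcal{I}^n$.
\end{proof}

In large characteristic, Frobenius provides a simpler choice of $q$ and a stronger conclusion. Frobenius also underlies the counterexamples of \cite{HS}.

\begin{theorem}\label{large p}
Let $h,n \geqslant 2$ and $\ch k = p > 2h^2n^2$. Then some prime $P$ of height $h$ in $k\llbracket x_0,\ldots,x_h\rrbracket$ satisfies $P^{(hn-1)} \nsubseteq P^n$.
\end{theorem}

\begin{proof}
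Let $m = hn-1$, $e = \lfloor p/m \rfloor \geqslant 2hn$, and $a = h(e-1)+1$. Put $y_h = z-y_1-\cdots-y_{h-1}$ and $q = y_h^e$. Since $a-1<p$, the coefficient of $(y_1\cdots y_h)^{e-1}$ in $z^{a-1} = (y_1+\cdots+y_h)^{a-1}$ is nonzero, so $z^{a-1} \notin \q$. On the other hand, $z^p = y_1^p+\cdots+y_h^p \in \q^m$, and
$$na-1 = me+(e-hn)+n-1 > me+m > p.$$
Thus \eqref{key} holds, and Proposition \ref{make prime} applies.
\end{proof}

\section{A criterion in dimension $3$}\label{section criterion}

We now turn to positive results. Let $R = k[x,y,z]$, graded with variables of positive degrees, and let $\m = (x,y,z)$. Let $P$ be a prime of height $2$ generated by the minors
$$f_1 = a_2b_3-a_3b_2, \qquad f_2 = a_3b_1-a_1b_3, \qquad f_3 = a_1b_2-a_2b_1$$
of a homogeneous matrix
$$M = \begin{pmatrix} a_1 & a_2 & a_3 \\ b_1 & b_2 & b_3 \end{pmatrix}$$
with entries in $\m$. Write $d_i = \deg f_i$. In $S = R[T_1,T_2,T_3]$, consider
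$$F = a_1T_1+a_2T_2+a_3T_3 \qquad \text{and} \qquad G = b_1T_1+b_2T_2+b_3T_3.$$
If $T_i$ is given degree $d_i$, these are homogeneous, and their degrees add up to $d_1+d_2+d_3$.

The ideal $P$ is of linear type: $F,G$ is a regular sequence, and $T_i \mapsto f_i$ identifies $S/(F,G)$ with the Rees algebra of $P$ (see \cite{Hun80}, \cite[Section 2]{Sec} and \cite[Section 3]{Gri}). Writing $S_m$ for the forms of degree $m$ in the $T_i$, the Koszul complex on $F,G$ gives free resolutions
\begin{equation}\label{resolution}
0 \longrightarrow S_{m-2} \longrightarrow S_{m-1}^2 \longrightarrow S_m \longrightarrow P^m \longrightarrow 0.
\end{equation}
Let $H = H^3_\m(R)$. Let $W_d$ be the module of forms $\omega$ of degree $d$ in $T_1,T_2,T_3$, with coefficients in $H$, such that $F\omega = G\omega = 0$. The following is a Matlis dual version of the criterion of \cite{Sec,Gri}. It makes no assumption on the characteristic.

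\begin{lemma}\label{criterion}
For $m \geqslant 2$, there are $R$-linear isomorphisms $P^{(m)}/P^m \cong W_{m-2}$ with the following properties.
\begin{enumerate}[(a)]
\item Let $2 \leqslant n \leqslant m$ and $g \in P^{(m)}$. If $\omega \in W_{m-2}$ and $\omega' \in W_{n-2}$ correspond to the classes of $g$ modulo $P^m$ and $P^n$, then
$$f_i^{m-n}\,\omega = T_i^{m-n}\,\omega' \qquad \text{for } i=1,2,3.$$
In particular, $g \in P^n$ if and only if $f_1^{m-n}\omega = 0$.
\item $P^{(m)}/P^m$ vanishes in degrees at least $d_1+d_2+d_3+(m-2)\max_i d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The only possible embedded prime of $P^m$ is $\m$, so
$$P^{(m)}/P^m = H^0_\m(R/P^m) \cong H^1_\m(P^m).$$
Since $H^i_\m(R) = 0$ for $i \neq 3$, the resolution \eqref{resolution} identifies $H^1_\m(P^m)$ with the kernel $W_{m-2}$ of $H \otimes S_{m-2} \to H \otimes S_{m-1}^2$. Multiplication by $T_i$ on the Koszul complex lifts $f_i \colon P^m \to P^{m+1}$. Hence $T_i \colon W_{m-2} \to W_{m-1}$ corresponds to $f_i \colon P^{(m)}/P^m \to P^{(m+1)}/P^{m+1}$.

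Both sides of the formula in (a) therefore represent the class of $f_i^{m-n}g$ in $P^{(m)}/P^m$. The last claim of (a) follows because multiplication by $T_1$ is injective on $H[T_1,T_2,T_3]$.

For (b), the isomorphism shifts degrees by $\deg F+\deg G = d_1+d_2+d_3$, and $H$ lives in negative degrees.
\end{proof}

We will annihilate elements of $W_d$ by restricting them to lines in the projective plane with coordinates $T_1,T_2,T_3$.

\begin{lemma}\label{line}
Let $N$ be a module over a commutative ring, and let $\omega \in N[T_1,T_2]$ be a form of degree $d$ killed by $c_1T_1+c_2T_2$ and $c_1'T_1+c_2'T_2$. Then $(c_1,c_2,c_1',c_2')^{d+1}\omega = 0$.
\end{lemma}

\begin{proof}
Suppose that a form $\eta$ is killed by both linear forms and is divisible by $T_1^iT_2^j$. From $T_1c_1\eta = -T_2c_2\eta$, we see that $c_1\eta$ is divisible by $T_1^iT_2^{j+1}$ and $c_2\eta$ by $T_1^{i+1}T_2^j$. The same holds for $c_1'$ and $c_2'$, and these four products are again killed by both linear forms. So multiplying $\omega$ by $d+1$ of the coefficients gives a form of degree $d$ divisible by a monomial of degree $d+1$, which must be $0$.
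\end{proof}

\section{Space monomial curves}\label{section curves}

By Herzog's theorem \cite{Her}, $P(a,b,c)$ is either a complete intersection or the ideal of maximal minors of a matrix
\begin{equation}\label{herzog}
\begin{pmatrix} x^{\alpha_1} & y^{\beta_1} & z^{\gamma_1} \\ z^{\gamma_2} & x^{\alpha_2} & y^{\beta_2} \end{pmatrix}
\end{equation}
with positive exponents. For Corollary \ref{toric}, it is useful to allow coefficients in the entries.

\begin{theorem}\label{thm curves}
Let $P$ be as in Section \ref{section criterion}, and suppose that the entries of $M$ are nonzero scalar multiples of those of a matrix \eqref{herzog}. Then $P^{(2n-1)} \subseteq P^n$ for all $n \geqslant 1$. In particular, this holds for every $P(a,b,c)$, in $k[x,y,z]$ and in $k\llbracket x,y,z\rrbracket$.
\end{theorem}

\begin{proof}
The last sentence follows from the first. Indeed, a complete intersection has $P^{(m)} = P^m$, and the symbolic powers of $P(a,b,c)$ are saturations with respect to $\m$, so they commute with completion.

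In each of the pairs $(a_1,b_2)$, $(a_2,b_3)$, $(a_3,b_1)$, one entry divides the other. After permuting rows and columns, we may assume that $a_1 \mid b_2$ and $a_2 \mid b_3$. Let $n \geqslant 2$, let $g \in P^{(2n-1)}$ be homogeneous, and let $\omega \in W_{2n-3}$ and $\omega' \in W_{n-2}$ be as in Lemma \ref{criterion}.

\smallskip
\noindent\emph{Case 1: $b_1 \mid a_3$.} All the entries of $M$ lie in $\mathfrak{a} = (a_1,a_2,b_1)$, so $P \subseteq \mathfrak{a}^2$. Let $\lambda$ be a new variable. Substituting $T_3 = \lambda T_1$ is an injective $R$-linear operation on forms, and it turns $\omega$ into a form in $H[\lambda][T_1,T_2]$ killed by
$$(a_1+\lambda a_3)T_1+a_2T_2 \qquad \text{and} \qquad (b_1+\lambda b_3)T_1+b_2T_2.$$
The ideal of $R[\lambda]$ generated by these four coefficients contains $a_2$. It then contains $b_1$, because $a_2 \mid b_3$, and then $a_1$, because $b_1 \mid a_3$. By Lemma \ref{line}, $\mathfrak{a}^{2n-2}\omega = 0$. Hence $f_1^{n-1}\omega = 0$, and $g \in P^n$.

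\smallskip
\noindent\emph{Case 2: $a_3 \mid b_1$ and $n \leqslant 3$.} Now $\omega'$ has degree at most $1$, so it suffices to show that the coefficient of each $T_i^{n-2}$ in $\omega'$ is $0$. Our divisibility conditions are invariant under cyclic permutations of the columns, so we may take $i=1$. By Lemma \ref{criterion}, this coefficient is $f_1^{n-1}\omega_1$, where $\omega_1$ is the coefficient of $T_1^{2n-3}$ in $\omega$.

The coefficient of $T_1^{2n-2}$ in $F\omega = 0$ gives $a_1\omega_1 = 0$, and so $b_2\omega_1 = 0$. Thus $f_1^{n-1}\omega_1 = (a_2b_3)^{n-1}\omega_1$, which is a multiple of $a_2^{2n-2}\omega_1$. This vanishes by Lemma \ref{line}, applied to $\omega(T_1,T_2,0)$.

\smallskip
\noindent\emph{Case 3: $a_3 \mid b_1$ and $n \geqslant 4$.} We use induction on $n$. Renumber the columns so that $d_1 \geqslant d_2 \geqslant d_3$; it is still true that $b_1$ is a multiple of $a_2$ or of $a_3$. Since $a_1 \notin P$ and $\sum a_if_i = 0$, the elements $f_2,f_3$ form a regular system of parameters of $R_P$. If $f_3 \mid g$, then $g/f_3 \in P^{(2n-2)} \subseteq P^{(2n-3)} \subseteq P^{n-1}$, and we are done.

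Suppose that $f_3 \nmid g$. A minimal homogeneous generator of a prime is irreducible, so $f_3,g$ is a regular sequence. We will show that the degree of $g$ is too large for $g$ to be nonzero in $P^{(n)}/P^n$.

Let $\alpha = \deg a_1$ and $\beta = \deg b_1$, so that $\deg F = d_1+\alpha$ and $\deg G = d_1+\beta$. Then
$$\sigma := \alpha+\beta = d_2+d_3-d_1 \leqslant d_3.$$
For a graded module $N$ of dimension $1$ with Hilbert series $h_N(t)$, put
$$e(N) = \deg x \,\deg y \,\deg z \cdot \lim_{t \to 1}\,(1-t)h_N(t).$$
The Koszul and Hilbert--Burch resolutions give $e(R/(f_3,g)) = d_3\deg g$ and
$$e(R/P) = \tfrac12\left( (d_1+\alpha)^2+(d_1+\beta)^2-d_1^2-d_2^2-d_3^2 \right) = d_2d_3-\alpha\beta.$$
The ring $R_P/(f_3,g)$ has length at least $2n-1$. By additivity of $e$,
$$\deg g \geqslant (2n-1)(d_2-\tau), \qquad \text{where } \tau = \alpha\beta/d_3.$$
Since $b_1$ is a multiple of some $a_j$ with $j \neq 1$, and $\deg a_j = \alpha+d_1-d_j$, we have
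$$\beta-\alpha \geqslant d_1-d_2 = d_3-\sigma \geqslant 0.$$
Consequently $4\alpha\beta \leqslant \sigma^2-(d_3-\sigma)^2 = d_3(2\sigma-d_3)$. This gives
$$\tau \leqslant d_3/4 \qquad \text{and} \qquad 2d_2-d_1-2\tau \geqslant \sigma-2\tau \geqslant d_3/2.$$
Therefore
$$\deg g-\big((n-1)d_1+d_2+d_3\big) \geqslant (n-1)(2d_2-d_1-2\tau)-d_3-\tau \geqslant \left( \frac{n-1}{2}-\frac54 \right)d_3 > 0,$$
and $g \in P^n$ by Lemma \ref{criterion}(b).
\end{proof}

The exponent $2n-1$ cannot be lowered. The curves below appear in \cite{FI}, where the elements $g$ are constructed recursively for a different purpose.

\begin{proposition}\label{sharp}
Let $n \geqslant 2$ and $P = P(2n,\,4n^2-6n+1,\,2n-1)$. Then $P^{(2n-2)} \nsubseteq P^n$.
\end{proposition}

\begin{proof}
The Laurent monomials $u = x^{2n-2}/z$ and $w = z^{2n-1}/x$ have the same degree as $y$, so $y-u$ and $y-w$ lie in $PR_P$. Consider
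$$g = \frac{u(y-w)^{2n-1}-w(y-u)^{2n-1}}{u-w} = (y-w)^{2n-1}+w\sum_{i+j=2n-2}(y-w)^i(y-u)^j.$$
The second expression shows that $g \in P^{2n-2}R_P$. The first shows that $g-y^{2n-1}$ is a linear combination of terms $y^{2n-1-i-j}u^iw^j$ with $1 \leqslant i,j \leqslant 2n-2$. Each such $u^iw^j$ is a monomial of $R$ divisible by $z$. So $g \in P^{(2n-2)}$ and $g \equiv y^{2n-1} \pmod{z}$.

On the other hand, $4n^2-6n+1$ is the Frobenius number of the semigroup $\langle 2n-1,2n\rangle$, so $y$ is the only monomial of its degree. Hence $P \subseteq (x,z,y^2)$, and $g \notin (x,z,y^{2n}) \supseteq P^n$. The same argument applies in $k\llbracket x,y,z\rrbracket$.
\end{proof}

Theorem \ref{thm curves} extends to more variables, and in particular to monomial curves in $\mathbb{P}^3$. We need two known facts about positively graded lattice ideals of height $2$ that are not complete intersections.
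\begin{enumerate}[(i)]
\item If such an ideal is radical and the field is infinite, then it has analytic spread $3$ and its Rees algebra is Cohen--Macaulay \cite{LM}.
\item In three variables, such an ideal is generated by the maximal minors of a matrix \eqref{herzog} \cite[Section 8]{OPV}.
\end{enumerate}

\begin{corollary}\label{toric}
Let $P \subseteq R = k[x_1,\ldots,x_N]$ be a positively graded toric prime of height $2$. Then $P^{(2n-1)} \subseteq P^n$ for all $n \geqslant 1$.
\end{corollary}

\begin{proof}
We may assume that $k$ is infinite and that $P$ is not a complete intersection. It suffices to check the containment in $R_Q$ for each embedded prime $Q$ of $P^n$. By (i) and \cite{Hun82}, $\operatorname{gr}_P(R)$ is Cohen--Macaulay. So $Q$ is contracted from a minimal prime of $\operatorname{gr}_P(R)$, and the height of $Q$ equals the analytic spread of $P_Q$, which is at most $3$. Thus $Q$ has height $3$. Being multigraded, it corresponds to a facet of the cone of the semigroup ring $R/P$. The variables outside $Q$ are those on the facet, and their degrees span a lattice of rank $N-3$.

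Suppose that $Q$ contains fewer than three variables. Then $P_Q$ contains a Laurent binomial $x^\ell-1$, with $\ell$ primitive, in the variables outside $Q$. The ring $R_Q/(x^\ell-1)$ is regular, so $P_Q$ is a complete intersection, and the containment holds.

Otherwise $Q$ is generated by three variables, say $x,y,z$. Then $R_Q$ is a localization of $K[x,y,z]$, where $K$ is the field generated by the other variables. The prime $P' = PK[x,y,z]$ is a lattice ideal twisted by a character with values in $K^\times$, and it is positively graded by the linear form defining the facet. Over $\overline{K}$, rescaling $x,y,z$ removes the twist. By (ii), either $P'$ is a complete intersection, or it is generated by the minors of a matrix \eqref{herzog} whose entries are multiplied by elements of $K^\times$. In the second case, Theorem \ref{thm curves} applies.
\end{proof}

In height $3$ the analogous statement is false. Our last example is in the spirit of the characteristic $p$ monomial curves that violate the Eisenbud--Mazur Conjecture \cite{EM}.

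\begin{example}\label{four space}
Let $\ch k = 5$, and let $P \subseteq k[x,y,w,z]$ define the curve $(t^{25},t^{105},t^{121},t^{352})$. The three binomials in
$$(x^4z-y^2w^2)^5+(y^5-x^{21})^2(w^5-x^{20}y)^2$$
belong to $P$. The terms $y^{10}w^{10}$ cancel, so this element equals $x^{20}g$, where $g \in P^{(4)}$ and $g \equiv z^5$ modulo $(x,y,w)$. Neither $352$ nor $704$ lies in the semigroup $\langle 25,105,121\rangle$, so $P \subseteq (x,y,w,z^3)$. Hence $g \notin P^2$, and Conjecture \ref{harbourne} fails for $P$.
\end{example}

We do not know whether Conjecture \ref{harbourne} holds for all toric primes in characteristic $0$.

\end{document}
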